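# The inviscid limit of quasi-periodic Navier–Stokes flows in every dimension, without reversibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Navier–Stokes equations on $\mathbb T^n$, $n\ge2$, with a small quasi-periodic force of mean zero. For most frequencies and mean velocities, chosen independently of the viscosity $\nu$, we construct a locally unique branch of quasi-periodic solutions that is $C^m$ in $\nu\in[0,\infty)$. In particular, the inviscid limit holds uniformly in time at rate $O(\nu)$. This was known for $n=2$ and odd forces, and the three-dimensional case had been left open.

## 1. Results

Let $b=d+n$, $\theta=(\varphi,x)\in\mathbb T^d\times\mathbb T^n$, $\lambda=(\omega,\zeta)\in\mathbb R^b$ and $D=\omega\cdot\partial_\varphi+\zeta\cdot\nabla$. The field $\zeta+u(\omega t,x)$ solves the Navier–Stokes equations with force $\varepsilon f(\omega t,x)$ when
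$$Du+u\cdot\nabla u-\nu\Delta u+\nabla\mathrm p=\varepsilon f,\qquad \operatorname{div}u=0,\qquad \int_{\mathbb T^b}u=0. \tag{1}$$
Integrating shows that $\int_{\mathbb T^b}f=0$ is necessary.

### Previous results

- Baldi and Montalto [BM] solved (1) for $n=3$, $\nu=0$ and most $\lambda$. They assume reversibility: $f(-\theta)=-f(\theta)$.
- Montalto [M] solved (1) in every dimension for fixed $\nu>0$, with constants that blow up as $\nu\to0$. He asked whether the Euler flows of [BM] can be recovered in that limit.
- Franzoi and Montalto [FM] treated $n=2$ and odd $f$. For most $\lambda$ and all $\nu>0$ they found solutions within $O(\nu)$ of the Euler solution, unique in a ball of radius $O(\nu)$. Their proof needs the linearized Euler operator to have purely imaginary spectrum, and they identify this as the obstacle in dimension three.

The later papers [CMT, BFMT, FFM] concern other two-dimensional models. To my knowledge the three results above are still the best ones for (1); see also the account in [FHM].

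### The new result

**Theorem.** Let $n\ge2$ and $d\ge0$. There is $\bar s=\bar s(n,d)$ with the following property. Fix integers $s\ge\bar s$ and $m\ge1$, a number $\delta\in(0,\frac12)$, and a bounded Borel set $\Omega\subset\mathbb R^b$. There are $S_*=S_*(n,d,s,m)$ and $a,\varepsilon_0>0$ such that, whenever
$$\|f\|_{C^{S_*}}\le1,\qquad \int_{\mathbb T^b}f=0,\qquad 0<\varepsilon<\varepsilon_0,$$
there is a Borel set $\mathcal O\subset\Omega$ with $|\Omega\setminus\mathcal O|\le\varepsilon^a$ on which the following statements hold.

1. For every $\lambda\in\mathcal O$ and **every** $\nu\ge0$, problem (1) has a solution $u_\nu\in H^s(\mathbb T^b;\mathbb R^n)$.
2. The map $\nu\mapsto u_\nu$ belongs to $C^m([0,\infty);H^s)$, and $\|\partial_\nu^lu_\nu\|_{H^s}\le\varepsilon^{1-\delta}$ for $0\le l\le m$. In particular,
$$\|u_\nu-u_0\|_{H^s}\le\varepsilon^{1-\delta}\nu .$$
3. For every $\nu\ge0$, $u_\nu$ is the only solution of (1) with $\|u\|_{H^{\bar s}}\le\varepsilon^\delta$.

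This improves [FM] in four ways: the dimension is arbitrary, the force has no symmetry, the branch is $C^m$ up to $\nu=0$, and the uniqueness radius is independent of $\nu$. The case $\nu=0$ also removes the reversibility assumption from [BM]. No dynamical stability is asserted, and the regularity thresholds are not optimized.

There are three immediate consequences.

- By Sobolev embedding, $u_\nu(\omega t,x)\to u_0(\omega t,x)$ at rate $O(\nu)$, uniformly on $\mathbb R\times\mathbb T^n$. Taylor's formula gives an expansion in $\nu$ with a uniform remainder $O(\nu^m)$.
- The rate is exact unless $f$ is a gradient plus a function of $\varphi$. Indeed, if $\partial_\nu u_\nu|_{\nu=0}=0$, differentiating (1) gives $\Delta u_0=0$.
- The scaling $U\mapsto\Gamma U(\Gamma t,x)$ multiplies $\lambda$ and $\nu$ by $\Gamma$ and the force by $\Gamma^2$. So for a smooth mean-zero force of any size, a $C^m$ branch on $\nu\in[0,\infty)$ exists for a set of $\lambda$ of density one at infinity.

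### Method and credit

We use no information on the real parts of the eigenvalues. A resonance is one complex equation in $(\lambda,\nu)$, so the resonant set should remain thin after $\nu$ is projected out. Section 4 proves this for non-normal, matrix-valued operators. At each scale, a resonance is reduced to a perturbed polynomial equation whose degree is bounded independently of the scale.

Straightening the transport field is taken from [FGMP, BM]. Lemma 1 is a version of Eliasson's almost reducibility [E], with nonresonant terms removed by a fixed point argument as in [HY]. Multiscale analysis with an auxiliary spectral parameter, Schur complements and exclusion of double resonances follows ideas in [B, BB]. We prove all the versions we need. The only estimates quoted are the classical tame estimates for changes of variables.

## 2. Notation

We may assume that $\Omega$ is a closed cube. Put $\mathcal P=\Omega\times[0,1]$. The following constants depend only on $n,d$:
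$$\tau=b+1,\quad m_0=n^6+1,\quad K_0=3m_0,\quad C_1=2\cdot3^{n+1}n(\tau+1)+3,$$
$$M=3C_1(K_0+1),\qquad A=6M,\qquad \mu=14Am_0(b+2).$$
Choose integers $p_0,s_1$ with
$$\chi:=(3/2)^{p_0}\ge3C_1\mu,\qquad s_1\ge2\chi\mu .$$
Set $s_2=s_1+b$, $\bar s=\mu+3b$ and $K=\max(K_0,m)$.

The scales are $L_{p+1}=L_p^{3/2}$. The number $L_0$ will be a negative power of $\varepsilon$ and is always assumed large. Constants $C$ do not depend on $L_0$, $\varepsilon$, the scale, the frequencies, or the point of $\mathcal P$.

The Diophantine set
$$\mathcal O_{-1}=\{\lambda\in\Omega:\ |\lambda\cdot k|\ge L_0^{-1}|k|^{-b}\ \text{ for all }k\in\mathbb Z^b\setminus\{0\}\}$$
satisfies $|\Omega\setminus\mathcal O_{-1}|\le C/L_0$. On this set,
$$|\lambda\cdot k|\ge L^{-\tau}\qquad(0<|k|\le L,\ L\ge L_0). \tag{2}$$

For $k\in\mathbb Z^b$, let $k_x\in\mathbb Z^n$ be its spatial part, $\langle k\rangle=1+|k|$ and $e_k=e^{\mathrm ik\cdot\theta}I_n$. Operators act on matrix-valued functions column by column. "Support" means Fourier support. We write $\Pi_L$ for truncation to $|k|\le L$, and $\Pi_L^\perp=I-\Pi_L$.

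Let $\mathbb E$ be the $x$-average and $\mathbb Q=I-\mathbb E$. Let $\mathbb P$ be the orthogonal projection onto divergence-free fields with zero $x$-average. Define
$$\|h\|_t=\sum_k\langle k\rangle^t|\hat h(k)|,\qquad \|h\|_t^*=\max_{|\alpha|\le K}\sup_{\mathcal P}\|\partial^\alpha_{\lambda,\nu}h\|_t,$$
$$N_{k,L}(h)=\sum_{k'}\Big(1+\frac{|k'-k|}{L}\Big)^{s_1}|\hat h(k')|,\qquad N_L=N_{0,L}.$$
The norms $N_{k,L}$ decrease as $L$ increases, and $N_{k,L}(gh)\le N_L(g)N_{k,L}(h)$. More generally, if $N_{q,L}(Xe_q)\le\eta$ for every $q$ in the support of $h$, then $N_{k,L}(Xh)\le\eta N_{k,L}(h)$. Comparing weights gives
$$N_{L'}(\Pi_\varrho^\perp h)\le(L/\varrho+L/L')^{s_1}N_L(h). \tag{3}$$

## 3. Two lemmas

**Lemma 1 (almost reducibility).** Let $\lambda\in\mathcal O_{-1}$, and let $R(\theta)$ be a complex $n\times n$ matrix function with $\|R\|_{s_1}\le L_0^{-s_1}$. For every $L\ge L_0$ there are matrix functions $B,F$ and a constant matrix $H$ such that
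$$DB+RB=B(H+F),\quad |H|\le1-L^{-1},\quad N_L(B^{\pm1})\le L,\quad N_L(F)\le L^{-M}.$$

*Proof.* For $L\le L_0^M$ take $B=I$, $H=0$, $F=R$. It remains to pass from $L$ to $L'=L^M$, which we do by conjugating $D+H+F$ three times. Put $M_0=n^2+\tau(n^2+1)$, so that $M\ge nM_0+2$.

First, triangularize $H$ unitarily and conjugate by $\operatorname{diag}(1,L^{-M_0},\dots,L^{-(n-1)M_0})$. The operator becomes $D+\operatorname{diag}(h_a)$ plus a term of $N_L$-norm at most $CL^{-M_0}$. Here $|h_a|\le|H|$.

Second, for $0\le l\le n^2$, write $a\sim_lc$ if
$$|h_a-h_c+\mathrm i\lambda\cdot q|\le L^{l-M_0}\quad\text{for some }|q|\le L^{l+1}.$$
These reflexive symmetric relations increase with $l$, so $\sim_l$ and $\sim_{l+1}$ coincide for some $l<n^2$. By the triangle inequality this relation is transitive. Let $\bar a$ be a fixed representative of the class of $a$, and let $q_a$ witness $a\sim_l\bar a$. Conjugation by $\operatorname{diag}(e^{\mathrm iq_a\cdot\theta})$ gives $D+H_0+F_0$, where
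$$H_0=\operatorname{diag}(h_{\bar a}),\qquad N_{L^{l+1}}(F_0)\le CL^{l-M_0}.$$
For $0<|q|\le L^{l+2}$ we have $|\mathrm i\lambda\cdot q+h_{\bar a}-h_{\bar c}|\ge L^{l+1-M_0}$. For different classes this follows from the choice of $l$, and for equal classes from (2).

Third, solve
$$DY+[H_0,Y]+\Pi_{L^{l+2}}\big(F_0(I+Y)\big)=(I+Y)H_1 .$$
Here $H_1$ is the mean of $F_0(I+Y)$, and $Y$ is supported in $0<|q|\le L^{l+2}$. After inverting $D+[H_0,\cdot]$, this is a fixed point problem on the unit ball of $N_{L^{l+1}}$. The map has size and Lipschitz constant at most $C/L$, so it has a fixed point. Conjugation by $I+Y$ gives $D+H'+F'$, where
$$H'=H_0+H_1,\qquad F'=(I+Y)^{-1}\Pi^\perp_{L^{l+2}}\big(F_0(I+Y)\big).$$

By (3), $N_{L'}(F')\le CL^{-s_1}\le (L')^{-M}$. Also $|H'|\le1-L^{-1}+CL^{-2}\le1-1/L'$. The total conjugation and its inverse have $N_{L'}$-norm at most $CL^{1+(n-1)M_0}\le L'$. ∎

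The next lemma is a quantitative form of the classical fact that the number of zeros of a map is bounded by the dimension of its local algebra.

**Lemma 2 (approximate zeros).** Let $Q\subset[-3,3]^3$ be a box with coordinates $(\sigma,t,y)$. For $c\in[\frac12,2]$ and $c'\in[0,2]$ put
$$z_1=\mathrm i\sigma+cy,\qquad z_2=-\mathrm i\sigma+cy,\qquad z_3=\mathrm i(\sigma+t)+c'y.$$
Let $\pi_1,\pi_2,\pi_3$ be monic polynomials of degree at most $n^2$, with coefficients bounded by $C_0$. There are $\epsilon_*,C_*>0$, depending only on $n$ and $C_0$, such that if $\|\phi_l\|_{C^{K_0}(Q)}\le\epsilon_*$ and $\eta>0$, then the set
$$\{\,|\pi_l(z_l)+\phi_l|\le\eta\ \text{ for }l=1,2,3\,\}\subset Q$$
is covered by $n^6$ balls of radius $C_*\eta^{1/m_0}$.

*Proof.* Otherwise the set contains a subset $X$ of $m_0$ points with mutual distances at least $\varrho=C_*\eta^{1/m_0}$. Fix a norm on the complex polynomials of degree at most $K_0$ in three variables. Give $\mathbb C^X$ the quotient norm $\|\cdot\|_X$ induced by restriction. Then
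$$\|v\|_X\le C\varrho^{-m_0}\max_X|v|,\qquad \|\phi|_X\|_X\le C\|\phi\|_{C^{K_0}(Q)}. \tag{4}$$
The first bound follows by Lagrange interpolation with products of affine functions. For the second, use tensor-product Newton interpolation on the grid generated by the coordinates of $X$. Its divided differences are bounded by derivatives of $\phi$, whatever the spacing of the nodes.

Lift $v\in\mathbb C^X$ to a polynomial $g$ of norm $\|v\|_X$. The forms $z_l$ are complex linear coordinates, and the coordinate change and its inverse are uniformly bounded. Successive division gives
$$g=g_0+\sum_{l=1}^3g_l\pi_l(z_l),\qquad \|g_l\|\le C\|v\|_X,$$
where $g_0$ has degree less than $n^2$ in each $z_l$. Write $\pi_l=(\pi_l+\phi_l)-\phi_l$ and apply (4). For suitable $C_*$ and $\epsilon_*$,
$$\|v-g_0|_X\|_X\le C(\eta\varrho^{-m_0}+\epsilon_*)\|v\|_X\le\tfrac12\|v\|_X .$$
Iterating shows that the restrictions of such $g_0$ span $\mathbb C^X$. But they form a space of dimension at most $n^6<m_0$, a contradiction. ∎

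## 4. Linear theory

An operator $R$ has *symbol* $R(\theta,j)$ if $Re_k=R(\theta,k_x)e_k$ for all $k$. Put
$$|R|_t=\sup_j\|R(\cdot,j)\|_t,\qquad |R|'=\sup_{|j'-j|=1}\langle j\rangle\|R(\cdot,j')-R(\cdot,j)\|_{s_1}.$$
We consider operators that preserve zero $x$-average and have the form
$$T=D+\nu(-\Delta+P)+R,\qquad P=\sum_{1\le|\alpha|\le2}a_\alpha(\theta)\partial_x^\alpha. \tag{5}$$
The $a_\alpha$ are real scalars, and $R$ has an $n\times n$ matrix symbol. Both depend in a $C^K$ way on $(\lambda,\nu)\in\mathcal P$. Set
$$[T]_t=\sum_\alpha\|a_\alpha\|_t^*+\sup_j\|R(\cdot,j)\|_t^*,$$
and define $[T-T']_t$ using the differences of the coefficients.

Throughout this section, $(T_p)$ is a finite or infinite sequence of such operators with
$$T_0=D-\nu\Delta,\qquad [T_{p+1}-T_p]_{s_2}\le L_p^{-s_2},\qquad |R_p|'\le1. \tag{H}$$
In particular $[T_p]_{s_2}\le2L_0^{-s_2}$. All objects of level $p$ will depend only on $T_0,\dots,T_p$.

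### 4.1 Regular pairs

For $j\in\mathbb Z^n$ and $\sigma\in\mathbb R$ define
$$T^{j,\sigma}=e^{-\mathrm ij\cdot x}\,T\,e^{\mathrm ij\cdot x}+\mathrm i(\sigma-\zeta\cdot j).$$
This operator acts on functions supported in $\mathbb L_j=\{q\in\mathbb Z^b:j+q_x\ne0\}$. We have $T^{0,0}=T$ and
$$e^{-\mathrm iq\cdot\theta}\,T^{j,\sigma}e^{\mathrm iq\cdot\theta}=T^{j+q_x,\,\sigma+\lambda\cdot q}. \tag{6}$$

Put $\gamma_p=\sum_{l=0}^pL_l^{-1}\le2/L_0$. For $j\ne0$, call $(j,\sigma)$ *$p$-regular* at $(\lambda,\nu)$ if there is a matrix function $g$, supported in $\mathbb L_j\cap\{|q|\le L_p\}$, with
$$\|g\|_0\le L_p^\mu,\qquad N_{L_p}(T_p^{j,\sigma}g-e_0)\le\gamma_p .$$
Otherwise call it *$p$-singular*. We also declare $(0,0)$ singular at every level. No other pair $(0,\sigma)$ is called singular.

For $j\neq0$ and $z=\mathrm i\sigma+\nu|j|^2\ne0$, (H) gives
$$N_1(T_p^{j,\sigma}z^{-1}e_0-e_0)\le L_0^{-s_1}(1+|z|^{-1}). \tag{7}$$
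We record two facts.

**(R1)** A $p$-singular pair satisfies $|z|<1$. If $p\le p_0$, it satisfies $|z|<L_p^{-\mu/2}$. Both statements follow from (7).

**(R2)** Suppose $|j|\le2L_l^A$ and $g$ witnesses $l$-regularity. Then $N_{L_l}(T_p^{j,\sigma}g-e_0)\le\gamma_p$ for all $p\ge l$, so the pair is $p$-regular. Indeed, replacing $T_p$ by $T_{p+1}$ adds an error of at most $CL_l^{2A+\mu}L_p^{-s_2}\le L_{p+1}^{-1}$.

Let $\mathcal O_p$ be the set of $\lambda\in\mathcal O_{p-1}$ satisfying the following condition **for all** $\nu\in[0,1]$.

> **(Sep$_p$)** If $(j,\sigma)$ is $p$-singular, $|j|\le L_p^A$, $q\in\mathbb L_j$ and $L_p^2\le|q|\le L_p^3$, then $(j+q_x,\sigma+\lambda\cdot q)$ is $p$-regular.

Regularity is a closed condition, because $g$ ranges over a compact set. Hence $\mathcal O_p$ is closed. Since $L_p^3=L_{p+1}^2$, the ranges of $|q|$ at successive levels leave no gaps.

### 4.2 An equation of bounded degree for singular pairs

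**Proposition 3.** Let $0<|j|\le2L_p^A$ and $\lambda_0\in\mathcal O_{p-1}$. Suppose $(j,\sigma_0)$ is $p$-singular at $(\lambda_0,\nu_0)$. Let $\mathcal C\subset\mathcal P\times\mathbb R$ consist of the points within $L_p^{-3A}$ of $(\lambda_0,\nu_0,\sigma_0)$ in each coordinate. Use the coordinate $y=\nu|j|^2$, and write
$$\eth=(\partial_\sigma,\ \partial_y,\ L_p^{-1}\partial_\lambda).$$
There are $c\in[\frac12,2]$, a monic polynomial $\pi$ of degree at most $n^2$ with coefficients bounded by $C$, and a function $\phi$ on $\mathcal C$ with $|\eth^\alpha\phi|\le C/L_0$ for $|\alpha|\le K_0$, such that
$$|\pi(\mathrm i\sigma+cy)+\phi|\le L_p^{-\mu/2}$$
at every point of $\mathcal C$ where $(j,\sigma)$ is $p$-singular.

*Proof.* If $p\le p_0$, take $c=1$, $\pi(z)=z$, $\phi=0$ and use (R1).

Assume $p'=p-p_0\ge1$, so that $L_p=L_{p'}^\chi$. Let $l_0\ge0$ be the least integer such that $l_0=p'$ or $|j|\le L_{l_0}^A$. Put $L=L_{l_0}$ and $T=T_p^{j,\sigma}$. Call $(\lambda_0,\nu_0,\sigma_0)$ the base point. By (R1), $|\sigma|\le2$ and $y\le2$ on $\mathcal C$. All derivatives below have order at most $K_0$. We use the formula
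$$Te_q=\Big[\mathrm i(\sigma+\lambda\cdot q)+y\,\frac{|j+q_x|^2+P(\theta,j+q_x)}{|j|^2}+R(\theta,j+q_x)\Big]e_q. \tag{8}$$

**Step 1: frequencies near the origin.** We construct the following objects:

- numbers $c\in[\frac12,2]$ and $r\ge L^2$, with $r^2\le L^{C_1}$;
- a set $\Sigma$ of at most $n$ frequencies, and the space $\mathbb V$ of $\mathbb C^n$-valued functions supported in $\Sigma$, normed by $\|\cdot\|_0$;
- an operator $H_*$ on $\mathbb V$ of norm at most $C$;
- a linear map $U=U(y)$ from $\mathbb V$ to functions supported in $\mathbb L_j$, and a linear map $V$ in the opposite direction;
- matrix functions $g_q$ supported in $\mathbb L_j$, for $q\in\mathbb L_j$ with $|q|\le r^2$.

Only $U$ varies on $\mathcal C$. With $z=\mathrm i\sigma+cy$, these objects will satisfy:

**(a)** $g_q$ is supported within distance $2r$ of $q$. The range of $U$ is supported in $|q|\le2r$, and $Ve_q=0$ for $|q|>2r$. With respect to $\|\cdot\|_0$, the norms of $g_q$, $\partial_y^lU$ and $V$ are at most $L^{C_1}$.

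**(b)** At the base point, $N_{q,r}(Tg_q+UVe_q-e_q)\le\frac14$.

**(c)** The map $\mathcal E=TU-U(z+H_*)$ satisfies $N_r(\eth^\alpha\mathcal Ev)\le L^{C_1-M}\|v\|_0$ on $\mathcal C$.

*Case $l_0=0$.* Here $|j|\le L_0^A$, so (R2) and (R1) give $|\sigma_0|<L_0^{-\mu/2}$. Take $r=L_0^2$, $c=1$, $\Sigma=\{0\}$ and $H_*=0$. Let $U$ be the inclusion and $Vh=\hat h(0)$. Set $g_0=0$ and
$$g_q=\big(\mathrm i(\sigma_0+\lambda_0\cdot q)+\nu_0|j+q_x|^2\big)^{-1}e_q\qquad(q\ne0).$$
By (2) the denominators have modulus at least $\frac12L_0^{-4\tau}$. Now (a) is immediate, (b) follows from (6) and (7), and (c) follows from (8) and (H).

*Case $l_0\ge1$.* Here $|j|>L_{l_0-1}^A=L^{4M}$, and we freeze the symbols. Let $a(\theta)$ be the principal symbol of $P$ at $j/|j|$, and let $R^\circ=R(\cdot,j)$, both taken at the base point. Put
$$D_0=\lambda_0\cdot\partial_\theta,\qquad T^\circ=\mathrm i\sigma+D_0+y(1+a)+R^\circ .$$
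For $|q|\le2L^{C_1}$, formula (8) and (H) give, on $\mathcal C$,
$$N_{q,1}\big(\eth^\alpha(T-T^\circ)e_q\big)\le C\langle q\rangle(|j|^{-1}+L_p^{-1})\le L^{-M}. \tag{9}$$
The bound $|R|'\le1$ is needed only for $\alpha=0$. A derivative that falls on a coefficient of $P$ or on $R$ carries a factor $|j|^{-2}$ or $L_p^{-1}$.

Let $\bar a$ be the mean of $a$, and set $c=1+\bar a$ and $\psi=D_0^{-1}(a-\bar a)$. Then $\|\psi\|_{s_1}\le L_0\|a\|_{s_2}\le1$. Apply Lemma 1 to $R^\circ$ at scale $L$, obtaining $B,H,F$. Since $\psi$ is scalar, $\tilde B_y=e^{-y\psi}B$ satisfies the operator identity
$$T^\circ\tilde B_y=\tilde B_y(z+D_0+H+F).$$
Truncate these matrix functions: $B_y=\Pi_{L^2}\tilde B_y$ and $B'=\Pi_{L^2}(\tilde B_{y_0}^{-1})$. Truncation commutes with $D_0$ and with constant matrices, and (3) bounds the remaining errors. Hence
$$T^\circ B_y=B_y(z+D_0+H)+F_y,$$
where $F_y$ is a multiplication operator and
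$$N_{L^2}(\partial_y^lB_y)+N_{L^2}(B')\le CL,\qquad N_{L^2}(\partial_y^lF_y)+N_{L^2}(B_{y_0}B'-I)\le CL^{1-M}. \tag{10}$$

Let $z_0=\mathrm i\sigma_0+cy_0$ and $r_*=L^{2\cdot3^{n+1}}$. Consider the frequencies $|q|\le r_*$ with
$$\operatorname{dist}(-z_0-\mathrm i\lambda_0\cdot q,\ \operatorname{spec}H)<r_*^{-\tau-1}.$$
By (2), each eigenvalue of $H$ accounts for at most one of them, so there are at most $n$. Choose $r\in\{L^{2\cdot3^l}:0\le l\le n\}$ such that none lies in $r<|q|\le r^3$. Let $\Sigma$ consist of those with $|q|\le r$.

Let $\Gamma$ be the Fourier multiplier equal to $(z_0+\mathrm i\lambda_0\cdot q+H)^{-1}$ on $\{|q|\le r^3\}\setminus\Sigma$, and zero elsewhere. Triangularizing $H$ gives $\|\Gamma\|\le Cr_*^{n(\tau+1)}=CL^{C_1-3}$. With $1_\Sigma$ the projection onto $\mathbb V$, define
$$g_q=B_{y_0}\Gamma B'e_q,\qquad U=B_y|_{\mathbb V},\qquad V=1_\Sigma B',\qquad H_*=(D_0+H)|_{\mathbb V}.$$
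On $\Sigma$ we have $|\lambda_0\cdot q|\le|z_0|+2$, so $\|H_*\|\le C$. All the supports lie in $|q|\le2r^2<|j|$, and (a) holds. Finally,
$$Tg_q+UVe_q-e_q=(T-T^\circ)g_q+(B_{y_0}B'-I)e_q+F_{y_0}\Gamma B'e_q$$
at the base point, and $\mathcal E=\big((T-T^\circ)B_y+F_y\big)|_{\mathbb V}$. So (9) and (10) give (b) and (c).

**Step 2: the remaining frequencies.** Put $\varrho=\max(r^2,L_{p'}^2)\le L_{p'}^{C_1}$ and $W(q)=1+|q|/r$.

Suppose $q\in\mathbb L_j$ and $r^2<|q|\le\varrho$. This can happen only if $l_0<p'$, and then $|j|\le L_{l_0}^A$. Choose $l$ with $l_0\le l<p'$ and $L_l^2\le|q|\le L_l^3$. By (R2), the pair $(j,\sigma_0)$ is $l$-singular. Therefore (Sep$_l$), (6) and (R2) provide $g_q$, supported within distance $L_l$ of $q$, such that at the base point
$$\|g_q\|_0\le|q|^{\mu/2}\le W(q)^\mu,\qquad N_{q,L_l}(Tg_q-e_q)\le2/L_0 .$$

Define $\mathcal Ge_q=g_q$ for $|q|\le\varrho$, and $\mathcal Ge_q=0$ otherwise. On $\mathcal C$ put
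$$\mathcal R=\Pi_\varrho-T\mathcal G-UV .$$
Let $X_t$ be the space of functions supported in $\mathbb L_j$, with norm $\sum W(q)^t|\hat h(q)|$. The norm of $X_{s_1}$ is $N_r$. Since
$$W(q')\le W(q)\Big(1+\frac{|q'-q|}{r+|q|}\Big),$$
the column estimates give $\|\mathcal R\|_{X_t\to X_t}\le\frac14$ at the base point, for $0\le t\le s_1$.

For $|\alpha|\ge1$, (8) gives $N_{q,1}(\eth^\alpha Te_q)\le C\langle q\rangle^2\le Cr^2W(q)^2$. Consequently
$$\|\eth^\alpha\mathcal R\|_{X_{t+\mu+2}\to X_t}\le CL^{2C_1}\qquad(0\le t\le s_1). \tag{11}$$
Moreover $\mathcal Re_q=0$ for $|q|>\varrho$. In the coordinates $(\sigma,y,L_p\lambda)$, the box $\mathcal C$ has diameter at most $CL_p^{-A}$. So, as an operator on $X_t$, $\mathcal R$ varies over $\mathcal C$ by at most
$$CL_p^{-A}L^{2C_1}\varrho^{\mu+2}\le CL_p^{1-A}\le\tfrac14 .$$
Thus $Z=(I-\mathcal R)^{-1}$ exists throughout $\mathcal C$ and has norm at most $2$ on these spaces. Differentiating the inverse, and using (11) and $s_1\ge K_0(\mu+2)$, we get
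$$\|\eth^\alpha Z\|_{X_{s_1}\to X_0}\le CL^{2C_1K_0}.$$

**Step 3: the Schur complement.** On $\mathbb V$, which has dimension at most $n^2$, define
$$E=z+H_*+VZ\mathcal E .$$
By (a), (c) and the last estimate,
$$\|\eth^\alpha(VZ\mathcal E)\|\le CL^{2C_1(K_0+1)-M}\le C/L_0 .$$
Hence $\det E=\pi(z)+\phi$, where $\pi(z)=\det(z+H_*)$ and $\phi$ satisfy the stated bounds. An empty determinant is $1$.

It remains to show that $|\det E|>L_p^{-\mu/2}$ implies $p$-regularity. In that case $\|E^{-1}\|\le CL_p^{\mu/2}$. Set
$$g=\mathcal GZe_0+(U-\mathcal GZ\mathcal E)E^{-1}VZe_0 .$$
This function is supported in $|q|\le2\varrho\le L_p$, and $\|g\|_0\le CL^{2C_1}L_p^{\mu/2}\le L_p^\mu$. From $T\mathcal GZ=I-UVZ-\Pi_\varrho^\perp Z$ we obtain
$$T(U-\mathcal GZ\mathcal E)=UE+\Pi_\varrho^\perp Z\mathcal E,$$
and therefore
$$Tg-e_0=\Pi_\varrho^\perp Z\big(\mathcal EE^{-1}VZe_0-e_0\big).$$
Since $r/L_p\le r/\varrho\le\varrho^{-1/2}\le1/L_{p'}$, inequality (3) gives
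$$N_{L_p}(Tg-e_0)\le(2/L_{p'})^{s_1}L_p^\mu\le CL_p^{-\mu}\le\gamma_p .$$
So the pair is $p$-regular. ∎

### 4.3 The measure estimate

**Proposition 4.** $|\mathcal O_{p-1}\setminus\mathcal O_p|\le CL_p^{-1}$.

*Proof.* Suppose (Sep$_p$) fails, and exchange the two singular pairs if necessary. We obtain $p$-singular pairs $(j,\sigma)$ and $(j',\sigma+\lambda\cdot q)$ with
$$j'=j+q_x,\qquad |j'|\le|j|\le2L_p^A,\qquad j\ne0,\qquad L_p^2\le|q|\le L_p^3 .$$
Fix $(j,q)$. There are at most $CL_p^{An+3b}$ choices. Call $(\lambda,\nu,\sigma)$ *bad* if $\lambda\in\mathcal O_{p-1}$ and both pairs are singular. By (R1), bad points have $|\sigma|<1$.

Divide $\mathcal P\times[-1,1]$ into at most $CL_p^{4A(b+2)}$ boxes with sides at most $L_p^{-4A}$. Consider a box containing a bad point, and apply Proposition 3 to both pairs at that point. If the second pair is $(0,0)$, use instead the exact equation $\mathrm i(\sigma+\lambda\cdot q)=0$. Both conclusions apply on the whole box, since $\sigma+\lambda\cdot q$ varies there by at most $CL_p^{3-4A}$.

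Restrict to a line $\lambda=\lambda^\perp+tq/|q|^2$ with $\lambda^\perp\cdot q=0$, and put $y=\nu|j|^2$. At bad points we have three inequalities: the one for the first pair, its complex conjugate, and the one for the second pair. They have the form considered in Lemma 2, with $\eta=L_p^{-\mu/2}$. Because $|q|\ge L_p$ and $|j'|\le|j|$, the error functions have $C^{K_0}$-norm at most $C/L_0$ in $(\sigma,t,y)$.

By Lemma 2, the values of $t$ for which these inequalities hold for some $(\sigma,y)$ have measure at most
$$CL_p^{-\mu/(2m_0)}=CL_p^{-7A(b+2)}.$$
By Fubini's theorem, the same bound holds for the corresponding set of $\lambda$. The number of choices of $j$, $q$ and the box is at most $CL_p^{6A(b+2)}$. Summing proves the claim. ∎

### 4.4 Right inverses

Let $\mathcal U_p\subset\mathcal P$ be defined by $\operatorname{dist}(\lambda,\mathcal O_p)<L_p^{-2\mu}$. Define $\mathcal U_p'$ in the same way with a quarter of this radius. Then $\mathcal U_{p+1}\subset\mathcal U_p'$. In this subsection all functions have zero $x$-average.

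**Proposition 5.** There is $\kappa_0=\kappa_0(n,d,K)$ such that the following holds for any $S$, provided $L_0$ is large in terms of $S$.

(i) There are a function $\psi_p$ and operators $\mathcal I_p,\mathcal Z_p$, all vanishing outside a compact subset of $\mathcal U_p$, such that
$$\psi_p=1\ \text{on }\mathcal U_p',\qquad \|\psi_p\|_{C^K}\le L_p^{\kappa_0},\qquad T_p\mathcal I_p=\psi_pI-\Pi_{L_p}^\perp\mathcal Z_p .$$
The range of $\mathcal I_p$ is supported in $|k|\le2L_p$, and for $0\le t\le S$,
$$\|\mathcal I_ph\|_t^*+\|\mathcal Z_ph\|_t^*\le L_p^{\kappa_0}\big(\|h\|_t^*+[T_p]_t\|h\|_0^*\big).$$

(ii) Suppose the sequence is infinite, with limit $T_\infty$. For $\lambda\in\bigcap_p\mathcal O_p$ and $\nu\in[0,1]$, the equation $T_\infty h=g$ has a solution with $\|h\|_2\le CL_0\|g\|_\mu$.

*Proof.* Fix a point of $\mathcal O_p\times[0,1]$. For each $k\in\mathbb L_0$ with $|k|\le L_p$ there is $g_k$, supported in $|k'|\le2|k|$, with
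$$\|g_k\|_0\le L_0|k|^{\mu/2},\qquad N_{k,|k|}(T_pg_k-e_k)\le2/L_0. \tag{12}$$
For $|k|\le L_0^2$ this follows from (6), (7) and the Diophantine condition. For $L_l^2\le|k|\le L_l^3$, apply (Sep$_l$) to the pair $(0,0)$, and then use (6) and (R2).

Keep the $g_k$ fixed on the parameter ball of radius $L_p^{-2\mu}$ about the chosen point. The error in (12) increases by at most $CL_p^{-\mu}$, so it stays below $3/L_0$. Define $\mathcal Ge_k=g_k$ for $|k|\le L_p$, and zero otherwise. Put $\mathcal R=\Pi_{L_p}-T_p\mathcal G$. By (12), this operator has norm at most $3/L_0$ for $\|\cdot\|_t$, $0\le t\le s_1$.

For any $t\le S$, split $\mathcal Re_k$ into the modes $|k'|\le4|k|$ and $|k'|>4|k|$. The latter come only from Fourier modes of $P_p$ and $R_p$ of size at least $|k'|/2$. Hence
$$\|\mathcal Re_k\|_t\le3\cdot4^tL_0^{-1}\langle k\rangle^t+CL_p^\mu[T_p]_t .$$
Therefore $Z=(I-\mathcal R)^{-1}$ satisfies
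$$\|Zh\|_t\le2\|h\|_t+CL_p^\mu[T_p]_t\|h\|_0,\qquad T_p\mathcal GZ=I-\Pi_{L_p}^\perp Z .$$
For $1\le|\alpha|\le K$ we also have
$$\|\mathcal Gh\|_t+\|(\partial_{\lambda,\nu}^\alpha\mathcal R)h\|_t\le CL_p^\mu\big(\|h\|_t+[T_p]_t\|h\|_0\big).$$
Differentiating the inverse gives the required bounds for $Z$ and $\mathcal GZ$ on the ball, with an exponent independent of $S$.

Choose smooth nonnegative cutoffs, compactly supported in such balls, with bounded overlap and sum $1$ on $\mathcal U_p'$. Their derivatives of order $l$ can be taken to be $O(L_p^{2\mu l})$. Let $\psi_p$ be their sum, and let $\mathcal I_p$ and $\mathcal Z_p$ be the corresponding weighted sums of the operators $\mathcal GZ$ and $Z$. This proves (i).

For (ii), (12) holds for $T_\infty$ and every $k\in\mathbb L_0$. Define $\mathcal G$ using all these columns. Then $\|\mathcal Gh\|_2\le CL_0\|h\|_\mu$, and $I-T_\infty\mathcal G$ has norm at most $\frac12$ for $\|\cdot\|_\mu$. A Neumann series finishes the proof. ∎

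## 5. Proof of the theorem

We use the classical tame estimates for composition and inversion [H, Part II, §2], in the following form. There is $\kappa'=\kappa'(b,K)$ such that, if $\|\beta\|_{\kappa'}^*$ is small, then $(\varphi,x)\mapsto(\varphi,x+\beta(\theta))$ is a diffeomorphism, and the operator $\mathcal Ah=h(\varphi,x+\beta)$ satisfies
$$\|\mathcal A^{\pm1}h\|_t^*\le C_t\big(\|h\|_{t+\kappa'}^*+\|\beta\|_{t+\kappa'}^*\|h\|_{\kappa'}^*\big). \tag{13}$$
Moreover, $(\beta,h)\mapsto\mathcal A^{\pm1}h$ is Lipschitz from bounded sets for $\|\cdot\|_{t+\kappa'}^*$ into $\|\cdot\|_t^*$. The fixed loss $\kappa'$ covers the parameter derivatives and the passage between $C^t$ norms and Fourier norms.

Below we choose $\Theta\ge K+2$ and $S$ depending only on $n,d,s,m$, and set
$$L_0=\varepsilon^{-\delta/(2\Theta)} .$$

### 5.1 Removing the spatial average

Let $\chi_0$ be smooth and even, zero near $0$, and equal to $1$ outside $(-1,1)$. On functions of $\varphi$, let $\mathcal D$ be the multiplier with symbol
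$$\frac{\chi_0(L_0|\ell|^b\,\omega\cdot\ell)}{\mathrm i\,\omega\cdot\ell},$$
taken to be zero when $\omega\cdot\ell=0$. For $\lambda\in\mathcal O_{-1}$ it inverts $\omega\cdot\partial_\varphi$ on mean-zero functions. Put
$$\mathsf m=\varepsilon\mathcal D\mathbb Ef,\qquad \mathsf c=\mathcal D\mathsf m,\qquad \mathsf f=\varepsilon\mathbb P\big[f(\varphi,x+\mathsf c(\varphi))\big].$$
If $S_*$ is large in terms of $S,K,b$, then
$$\|\mathsf m\|_{S+\kappa'}^*+\|\mathsf c\|_{S+\kappa'}^*\le C\varepsilon L_0^{K+2}\le C\varepsilon^{1-\delta/2},\qquad \|\mathsf f\|_S^*\le C\varepsilon .$$

For $\lambda\in\mathcal O_{-1}$, every solution of (1) has $x$-average $\mathsf m$. Write it as $\mathsf m(\varphi)+u(\varphi,x-\mathsf c(\varphi))$. Then (1) is equivalent to
$$\Phi_1(u):=Du-\nu\Delta u+\mathbb P(u\cdot\nabla u)-\mathsf f=0,\qquad u=\mathbb Pu. \tag{14}$$
We solve this together with the straightening equation
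$$\Phi_2(u,\beta):=(D+u\cdot\nabla)\beta+u=0,\qquad \beta=\mathbb Q\beta .$$
Write $w=(u,\beta)$ and $\Phi=(\Phi_1,\Phi_2)$. Since $u=\mathbb Pu$, the operator $D+u\cdot\nabla$ commutes with $\mathbb Q$, and $\mathbb E\Phi_2=0$. The chain rule gives
$$(D+u\cdot\nabla)\mathcal Ah=\mathcal ADh+\Phi_2\cdot\mathcal A\nabla h. \tag{15}$$

### 5.2 The linearized operator and its adjoint

Let $G$ be the matrix with $Gh=h\cdot\nabla u$. On the range of $\mathbb P$, the derivative $\Phi_1'(u)$ and its $L^2$-adjoint are
$$\mathcal K^+=\mathbb P(D+u\cdot\nabla-\nu\Delta+G),\qquad \mathcal K^-=\mathbb P(-D-u\cdot\nabla-\nu\Delta+G^T).$$
Put $G^+=G-G^T$ and $G^-=2G^T$. On all vector fields define
$$\mathcal L^\pm=\pm(D+u\cdot\nabla+G^T\mathbb Q)-\nu\Delta+G^\pm\mathbb P .$$
These operators preserve functions of $\varphi$ alone. They also preserve gradients, because $(u\cdot\nabla+G^T)\nabla\phi=\nabla(u\cdot\nabla\phi)$. Hence $\mathbb P\mathcal L^\pm=\mathcal K^\pm\mathbb P$.

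Write $\tilde X=\mathcal A^{-1}X\mathcal A$, and set
$$T^\pm(w)=\pm D+\mathbb Q\big(-\nu\tilde\Delta\pm\tilde G^T\tilde{\mathbb Q}+\tilde G^\pm\tilde{\mathbb P}\big).$$
From (15) and $\mathcal A\mathbb E=\mathbb E$ we get
$$\mathcal K^\pm\mathbb P\mathcal Ah=\mathbb P\mathcal AT^\pm h\pm\mathbb P(\Phi_2\cdot\mathcal A\nabla h). \tag{16}$$
Whenever Section 4 is applied to $T^-$, we first reflect $\theta\mapsto-\theta$. This changes $-D$ into $D$.

**Lemma 6.** There is $\kappa_1=\kappa_1(n,d,K)\ge\max(s_2,\kappa')$ such that, if $\|w\|_{\kappa_1}^*$ and $\|w'\|_{\kappa_1}^*$ are small, then $T^\pm(w)$ has the form (5), and
$$[T^\pm(w)]_t\le C_t\|w\|_{t+\kappa_1}^*,\qquad [T^\pm(w)-T^\pm(w')]_{s_2}\le C\|w-w'\|_{\kappa_1}^*,\qquad |R^\pm|'\le1 .$$

*Proof.* We have $\tilde\partial_a=\partial_a+\sum_c(\mathcal A^{-1}\partial_a\beta_c)\partial_c$. Thus $-\tilde\Delta=-\Delta+P$ with $P$ as in (5), and
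$$R^\pm=\mathbb Q(\pm\tilde G^T\tilde{\mathbb Q}+\tilde G^\pm\tilde{\mathbb P})-\nu\mathbb EP .$$
Here $\mathbb EPh=\mathbb E((P^T1)h)$, where $P^T$ is the formal transpose. Also $\tilde{\mathbb E}h=\mathbb E(Jh)$, where $J=\mathcal A^{-1}\big(1/\det(I+\nabla\beta)\big)$. With $\Xi=\mathbb E-\Delta$,
$$\tilde{\mathbb P}_{ac}=\delta_{ac}\tilde{\mathbb Q}+(\tilde\partial_a\tilde\partial_c\Xi^{-1})(\tilde\Xi\,\Xi^{-1})^{-1}.$$
So $R^\pm$ is built by sums and products from three kinds of factors:

- the fixed multipliers $\mathbb E$ and $\partial_x^\alpha\Xi^{-1}$, $|\alpha|\le2$, for which $|\cdot|_t$ and $|\cdot|'$ are finite;
- multiplications by functions controlled by (13);
- the inverse of $\tilde\Xi\,\Xi^{-1}=I+X$, where $X$ is built from the first two kinds and vanishes at $w=0$.

Every term of $R^\pm$ contains a multiplication factor that vanishes at $w=0$.

The symbol of a product is $\sum_qe^{\mathrm iq\cdot\theta}R_1(\theta,j+q_x)\hat R_2(q,j)$. Using $\langle j\rangle\le\langle j+q_x\rangle\langle q\rangle$ for the last inequality below, we obtain
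$$|R_1R_2|_t\le C_t(|R_1|_t|R_2|_0+|R_1|_0|R_2|_t),\qquad |X^l|_t\le l^{t+1}|X|_0^{l-1}|X|_t,$$
$$|R_1R_2|'\le|R_1|'|R_2|_{s_1+1}+|R_1|_{s_1}|R_2|' .$$
In particular $|\cdot|_{s_1+1}+|\cdot|'$ is an algebra norm. The Neumann series for $(I+X)^{-1}$ converges in this norm. Together with its parameter derivatives, it also satisfies tame bounds in $|\cdot|_t$. The three estimates now follow from (13), its Lipschitz version, Leibniz's rule and the resolvent identity. ∎

### 5.3 The iteration for $0\le\nu\le1$

Start with $w_0=0$. Suppose $w_0,\dots,w_p$ have been defined on $\mathcal P$. Assume that $w_p$ is supported in $|k|\le L_p$, that $\|w_p\|_{\kappa_1}^*$ is small, and that the operators $T_l=T^+(w_l)$ satisfy (H). We use the sets and operators of Section 4 for this sequence.

Let $g=(g_1,g_2)$ be real and supported in $|k|\le L_p$, with $g_1=\mathbb Pg_1$ and $g_2=\mathbb Qg_2$. Define $\mathcal J_pg=(\dot u,\dot\beta)$ by
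$$h_1=\operatorname{Re}\mathcal I_p\mathbb Q\mathcal A^{-1}g_1,\qquad \dot u=\mathbb P\mathcal Ah_1,\qquad g'=g_2-\dot u-\dot u\cdot\nabla\beta_p,$$
$$h_2=\psi_pD^{-1}\Pi_{L_p}\mathbb Q\mathcal A^{-1}g',\qquad \dot\beta=\mathbb Q\mathcal Ah_2 .$$
This is well defined, since $|\lambda\cdot k|\ge\frac12L_p^{-\tau}$ on $\mathcal U_p$ for $0<|k|\le L_p$.

By (15), (16) and Proposition 5, the two components of $\Phi'(w_p)\mathcal J_pg-g$ on $\mathcal U_p'$ are
$$\mathbb P(\Phi_2\cdot\mathcal A\nabla h_1)-\operatorname{Re}\mathbb P\mathcal A\Pi_{L_p}^\perp\mathcal Z_p\mathbb Q\mathcal A^{-1}g_1$$
and
$$\mathbb Q(\Phi_2\cdot\mathcal A\nabla h_2)-\mathbb Q\mathcal A\Pi_{L_p}^\perp\mathbb Q\mathcal A^{-1}g' .$$

The functions $w_p,g,h_1,h_2$ are supported in $|k|\le2L_p$. So each fixed loss of derivatives in (13) and Lemma 6 costs only a fixed power of $L_p$. Also $\|\Pi_{L_p}^\perp h\|_t\le L_p^{t-S}\|h\|_S$ for $t\le S$.

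Write $\|\cdot\|_{0,\mathcal U}^*$ for the norm with the supremum restricted to $\mathcal U$, and put $\mathsf B=\|g\|_S^*+\|w_p\|_S^*\|g\|_0^*$. For an exponent $\kappa_2$ **independent of $S$**, we obtain
$$\|\mathcal J_pg\|_0^*\le L_p^{\kappa_2}\|g\|_{0,\mathcal U_p}^*,\qquad \|\mathcal J_pg\|_S^*\le L_p^{\kappa_2}\mathsf B,$$
$$\|\Phi'(w_p)\mathcal J_pg-g\|_{0,\mathcal U_p'}^*\le L_p^{\kappa_2}\|\Phi(w_p)\|_{0,\mathcal U_p}^*\|g\|_{0,\mathcal U_p}^*+L_p^{\kappa_2-S}\mathsf B. \tag{17}$$

Now take $g=\Pi_{L_p}\Phi(w_p)$ and define
$$w_{p+1}=w_p-\Pi_{L_p}\mathcal J_pg,\qquad \mathsf e_p=\|\Phi(w_p)\|_{0,\mathcal U_p}^*,\qquad \mathsf b_p=\|w_p\|_S^*+\|\mathsf f\|_S^* .$$
Then $\mathsf B\le CL_p^2\mathsf b_p$. If $\mathcal N$ denotes the quadratic part of $\Phi$, we have the identity
$$\Phi(w_{p+1})=\Pi_{L_p}^\perp\Phi(w_p)-\big(\Phi'(w_p)\mathcal J_pg-g\big)+\Phi'(w_p)\Pi_{L_p}^\perp\mathcal J_pg+\mathcal N(w_{p+1}-w_p).$$
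Thus (17) gives, with $\kappa=\kappa(n,d,K)$,
$$\|w_{p+1}-w_p\|_0^*\le L_p^\kappa\mathsf e_p,\qquad \mathsf b_{p+1}\le L_p^\kappa\mathsf b_p,$$
$$\|\Phi(w_{p+1})\|^*_{0,\mathcal U'_p}\le L_p^\kappa\mathsf e_p^2+L_p^{\kappa-S}\mathsf b_p. \tag{18}$$

Choose
$$s'=\max(s,\kappa_1),\qquad \Theta=2\kappa+s'+s_2+K+2,\qquad S=3\kappa+2\Theta,$$
and put $\epsilon_1=L_0^\Theta\|\mathsf f\|_S^*\le C\varepsilon^{1-\delta/2}$. We claim that
$$\mathsf e_p\le\epsilon_1L_p^{-\Theta},\qquad \mathsf b_p\le\epsilon_1L_p^{2\kappa}.$$
This holds for $p=0$. If it holds up to $p$, then (18) gives $\mathsf b_{p+1}\le\epsilon_1L_{p+1}^{2\kappa}$ and
$$\|w_{p+1}-w_p\|_{s'}^*\le\epsilon_1L_p^{-s_2-1}.$$
So $w_{p+1}$ remains small, and Lemma 6 gives (H) at the next level for both $T^+$ and $T^-$. Since $\mathcal U_{p+1}\subset\mathcal U_p'$, (18) also gives
$$\mathsf e_{p+1}\le\epsilon_1\big(L_p^{\kappa-2\Theta}+L_p^{-2\Theta}\big)\le\epsilon_1L_{p+1}^{-\Theta}.$$
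This closes the induction.

The limit $w=(u,\beta)$ satisfies $\|w\|_{s'}^*\le\epsilon_1$. Let $\mathcal O$ be the intersection of all the sets $\mathcal O_p$ for the two sequences $T^\pm(w_p)$. By Proposition 4,
$$|\Omega\setminus\mathcal O|\le C/L_0\le\varepsilon^a,\qquad a=\delta/(4\Theta).$$
On $\mathcal O\times[0,1]$ we have $\Phi(w)=0$. Undoing the substitution of §5.1 proves statements 1 and 2 for $\nu\le1$.

### 5.4 Uniqueness for $0\le\nu\le1$

Fix $(\lambda,\nu)\in\mathcal O\times[0,1]$. A solution as in statement 3 gives a solution $u+v$ of (14) with $\|v\|_{H^{\bar s}}\le C\varepsilon^\delta$. Subtracting the two equations yields
$$\mathcal K^+v=-\mathbb P(v\cdot\nabla v).$$

Let $g=\mathbb Pg$ be smooth. Apply Proposition 5(ii) to $T^-(w)$ with right-hand side $\mathbb Q\mathcal A^{-1}g$, and use (16) with $\Phi_2=0$. This gives $h=\mathbb Ph\in H^2$ with
$$\mathcal K^-h=g,\qquad \|h\|_{L^2}\le CL_0\|g\|_{H^{\mu+b}}.$$
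Hence $\langle v,g\rangle=-\langle v\cdot\nabla v,h\rangle$. By duality, Sobolev embedding and interpolation,
$$\|v\|_{H^{-\mu-b}}\le CL_0\|v\|_{H^b}^2\le CL_0\|v\|_{H^{\mu+3b}}\|v\|_{H^{-\mu-b}} .$$
Since $\bar s=\mu+3b$ and $CL_0\varepsilon^\delta<1$, we conclude that $v=0$.

### 5.5 Large viscosity

For $\nu\ge\frac12$, write (14) as
$$u=(D-\nu\Delta)^{-1}\big(\mathsf f-\mathbb P\operatorname{div}(u\otimes u)\big).$$
For $k_x\ne0$, the multiplier $(\mathrm i\lambda\cdot k+\nu|k_x|^2)^{-1}$ and its first $m$ derivatives in $\nu$ are bounded by $C|k_x|^{-2}$. The right-hand side is therefore a contraction on a small ball of fixed radius, both for $\|\cdot\|_0$ and for $\|\cdot\|_s$.

Its fixed point is $C^m$ in $\nu$, with $\|\partial_\nu^lu\|_s\le C\varepsilon$ for $l\le m$. Uniqueness in the $\|\cdot\|_0$-ball gives statement 3 in this range. It also shows that the fixed point agrees on $[\frac12,1]$ with the solution of §5.3. The two pieces therefore form one $C^m$ branch on $[0,\infty)$, and the theorem is proved. ∎
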